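\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\g}{\mathsf g}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sA}{\mathscr A}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The averaging process beyond the critical KPZ scale}
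\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Drillick, Parekh and Sau proved that the averaging process on $\Z$, tilted and observed at time $N$ near $N^{7/8}$, converges as a random measure to the multiplicative stochastic heat equation (SHE). We show that this convergence holds at individual sites, and that the SHE continues to describe the process beyond the critical scale.

At distance $N^\lambda$ with $7/8<\lambda<10/11$, the logarithm of the mass has GUE Tracy--Widom fluctuations and converges to the directed landscape. In the whole range $N^{7/8}\ll x\ll N$, the mass at $x$ equals its mean times $\exp\{-(1+o(1))\,x^8/(96N^7)\}$. This proves the conjectured order of the supercritical correction and identifies its constant.

The proof replaces the Poisson clocks by white noise, one time block after another. It rests on an explicit quadratic corrector and on the Brownian invariant measures of the SHE.
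\end{abstract}
\maketitle

\section{Introduction, model and main results}

Place independent rate-one Poisson clocks on the bonds of $\Z$. In the \emph{averaging process}, each ring replaces the masses at the two ends of its bond by their mean. Let $K_{s,t}(x,y)$ be the mass at $y$ at time $t$, when the process starts at time $s$ from a unit mass at $x$, and let $\eta_t=K_{0,t}(0,\cdot)$. Given the clocks, $K$ is the transition kernel of a random walk in a space-time random environment (RWRE). The mean $\E[\eta_t]=\pp_t$ is the kernel of the simple symmetric walk with total jump rate one. We study the quenched correction
\[
H(t,x):=\log\frac{\eta_t(x)}{\pp_t(x)}\in[-\infty,\infty)
\]
at times of order $N$ and positions of order $N^\lambda$.

\subsection{Fluctuation regimes}
Drillick, Parekh and Sau \cite{DPS} found that the critical exponent of this model is $\lambda_c=7/8$. Their main result \cite[Theorem 1.1]{DPS} is that at $\lambda=7/8$ the exponentially tilted mass profile converges, as a measure-valued process, to the multiplicative SHE with noise coefficient $1/\sqrt2$. The limit concerns averages over windows of width $N^{1/2}$, so it gives no limit for $H$ itself.

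For $\lambda>7/8$ they show that the variance of the tilted field diverges, and they leave its typical behavior open. They conjecture \cite[Section 1.1]{DPS} that
\begin{equation}\label{eq:conj}
-H\big(tN,\lfloor tN^\lambda+zN^{1/2}\rfloor\big)\ \text{ is typically of order }\ tN^{8\lambda-7},
\end{equation}
and they ask for the centering and the limit law of the fluctuations \cite[Section 1.5]{DPS}.

\subsection{Main results}
Given a velocity $v=v_N>0$, set
\[
\beta:=\operatorname{arcsinh}v,\qquad \sigma^2:=\frac{v^4}2,\qquad T:=\sigma^4N=\frac{v^8N}4 .
\]
The choice $v=N^{\lambda-1}$ gives $T=N^{8\lambda-7}/4$. Define the tilt and the tilted kernel by
\[
\vartheta_t(x)=\vartheta^\beta_t(x):=e^{\beta x-t(\cosh\beta-1)},\qquad
K^\beta_{s,t}(x,y):=\vartheta_{t-s}(y-x)\,K_{s,t}(x,y).
\]
Let $\cZ(s,x;t,y)$ be the propagator of the SHE $\partial_t\cZ=\frac12\partial_y^2\cZ+\cZ\xi$, and let $\mathcal L(s,x;t,y)$ be the directed landscape \cite{DOV}. In the next two theorems, $\Longrightarrow$ means convergence of finite-dimensional distributions in $0\le s<t$ and $x,y\in\R$.

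\subsubsection{Critical regime}
The limit of \cite{DPS} holds without any spatial averaging.

\begin{theorem}\label{th:crit}
Let $v=N^{-1/8}$. Then, as $N\to\infty$,
\[
N^{1/2}K^\beta_{sN,tN}\big(\lfloor vsN+xN^{1/2}\rfloor,\lfloor vtN+yN^{1/2}\rfloor\big)
\Longrightarrow \tfrac12\cZ\big(\tfrac s4,\tfrac x2;\tfrac t4,\tfrac y2\big).
\]
\end{theorem}

The right-hand side is the propagator of the SHE with noise coefficient $1/\sqrt2$. It is positive, so the logarithms converge as well, to the narrow-wedge solution of the KPZ equation.

\subsubsection{Supercritical regime}
Our main result lets $T$ diverge.

\begin{theorem}\label{th:DL}
Suppose that $v\to0$, $T\to\infty$, and $T\le v^{-3+\delta}$ for some $\delta>0$. This covers $v=N^{\lambda-1}$ for every $\lambda\in(7/8,10/11)$. With $L_N:=2^{1/3}T^{2/3}\sigma^{-2}$,
\[
\Big(\frac2T\Big)^{1/3}\Big\{\log\Big(\sigma^{-2}K^\beta_{sN,tN}\big(\lfloor vsN+xL_N\rfloor,\lfloor vtN+yL_N\rfloor\big)\Big)+\frac{(t-s)T}{24}\Big\}\Longrightarrow\mathcal L(s,x;t,y).
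\]
In particular, if $x_N=vN$ is an integer, then
\begin{equation}\label{eq:TW}
\frac{H(N,x_N)+\frac1{96}\,x_N^8/N^7}{\frac12\,(x_N^8/N^7)^{1/3}}
\end{equation}
converges in law to the GUE Tracy--Widom distribution.
\end{theorem}

At first order we can treat all supercritical moderate deviations.

\begin{theorem}\label{th:LLN}
Let $x_N$ be integers with $N^{7/8}\ll x_N\ll N$. Then
\[
\frac{H(N,x_N)}{x_N^8/N^7}\longrightarrow-\frac1{96}\qquad\text{in probability}.
\]
If moreover $v=x_N/N\le N^{-\delta}$ for some $\delta>0$, then
\begin{equation}\label{eq:rate}
H(N,x_N)=-\frac{T}{24}+O_\P\big(T^{1/3}+v^{2-\delta}T\big).
\end{equation}
\end{theorem}

Thus \eqref{eq:conj} holds for every $\lambda\in(7/8,1)$, with constant $1/96$. Since $x_N/N$ may vanish arbitrarily slowly, the theorem also covers large deviations in the limit of small velocity.

\begin{remark}
The endpoint $\lambda=1$, which is included in the conjecture of \cite{DPS}, has to be excluded. The right end of the support of $\eta_t$ is a rate-one Poisson process, so $\P(H(N,N)=-\infty)\to1/2$.
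\end{remark}

\subsection{Further remarks and technical challenges}

\subsubsection{Earlier work}
SHE limits at the critical scale are known for large classes of RWRE \cite{DDP,Par}. Beyond that scale, Tracy--Widom limits are known for exactly solvable walks \cite{BC}, and for static environments near a coordinate axis \cite{GRSZ}. Yilmaz and Zeitouni \cite{YZ} showed that the quenched and annealed rate functions differ for a class of space-time RWRE.

The closest results concern directed polymers with independent weights. Krishnan and Quastel \cite{KQ} and Ransford \cite{Ran} obtained Tracy--Widom limits in part of the intermediate disorder regime, by Lindeberg replacement with the log-gamma polymer. Nakashima \cite{Nak} identified the high-temperature free energy with that of the SHE, which is the polymer analogue of Theorem \ref{th:LLN}. In our model a single ring changes the kernel by an amount of order one, so the disorder cannot be replaced one variable at a time.

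\subsubsection{Proof strategy}
We run the averaging process up to an intermediate time and the SHE afterwards, and we move the intermediate time. The moments of the two models are never matched. Instead, Proposition \ref{pr:block} shows that exchanging one time block costs about $v^2$. The two noises have different quadratic variations, and their difference is cancelled by a corrector built from the dissipation of $\sum_x\eta_t(x)^2$.

This estimate allows arbitrary data on the averaging side and asks for regularity only on the SHE side. There, regularity is available at all times, by comparison with stationary solutions. Summing over blocks gives an error of about $v^2T$ (Theorem \ref{th:comp}). This is smaller than $T^{1/3}$ when $\lambda<10/11$, and it is always $o(T)$.

Several ingredients are borrowed. Replacement is used as in \cite{KQ,Ran}; an exchange argument of a different kind appears in \cite{DZ}. Correctors are a classical tool in homogenization. The monotone comparison with stationary solutions is familiar from last passage percolation \cite{CP}. The renewal equation in Lemma \ref{le:energy} comes from \cite[Section 6.2]{DPS}, and Nash inequalities were applied to the averaging process in \cite{QS}. We do not use the theorems of \cite{DPS}, and we do not reprove their tightness result in path space.

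\subsubsection{Further questions}
We expect Tracy--Widom fluctuations for all $\lambda\in(7/8,1)$, around a suitable centering. We do not prove this for $\lambda\ge10/11$, where we only have \eqref{eq:rate}. A formal two-particle computation suggests that the next term in the centering is $v^{10}N/192$. This term reaches the size $T^{1/3}$ exactly at $\lambda=10/11$, so the exponent $10/11$ should be optimal for the explicit statement \eqref{eq:TW}. We do not prove this either.

\subsection*{Organization of the paper}
Section \ref{sec:SHE} collects estimates on the SHE and its lattice version, and Section \ref{sec:avg} collects estimates on the averaging process. We compare the two models on one block in Section \ref{sec:block}, and over long times in Section \ref{sec:long}. Section \ref{sec:point} provides the passage from averages to single sites. The three theorems are proved in Section \ref{sec:proofs}.

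\section{The stochastic heat equation and its lattice version}\label{sec:SHE}

Throughout, $\eps\in(0,1/10]$ is fixed, $\beta$ is small, and
\[
\ell:=\beta^{-4+\eps},\qquad m:=\ell^2,\qquad\text{so that}\qquad \sigma^2\ell\asymp\beta^\eps,\quad \beta^2\le\ell^{-1/2}\le\beta .
\]
Constants in $\lesssim$ and $\asymp$ may depend on $\eps$, on a moment exponent $p\ge2$, and on the number $k$ of observables. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm, $|u|_2^2=\sum_xu(x)^2$, $\nabla u(x)=u(x+1)-u(x)$, and $\Delta$ for the discrete Laplacian. Kernels act on measures as $uK$ and on functions as $Kf$, and $\la u,f\ra$ is the integral of $f$ against $u$.

\subsection{Known results}
We use the following facts. Here $B$ is a standard two-sided Brownian motion independent of $\cZ$.
\begin{enumerate}[(S1)]
\item \cite{AJRS} The field $\cZ$ is continuous and positive, satisfies the Chapman--Kolmogorov equation, and is independent over disjoint time intervals. Its law is invariant under translations and time reversal, and
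\[
\cZ(s,x+as;t,y+at)\overset{d}=e^{-a(y-x)-a^2(t-s)/2}\cZ(s,x;t,y)
\]
as processes. For $x<x'$ and $y<y'$,
\[
\cZ(s,x;t,y)\,\cZ(s,x';t,y')\ge\cZ(s,x;t,y')\,\cZ(s,x';t,y).
\]
\item \cite{BG} For $a\in\R$, the process $x\mapsto\log\int\cZ(s,x;t,y)e^{B(y)+ay}\dd y$ has the increments of a standard Brownian motion with drift $a$.
\item \cite{BCFV} As $T\to\infty$, $\log\int\cZ(0,0;T,y)e^{B(y)}\dd y=-T/24+O_\P(T^{1/3})$.
\item \cite{Wu} As $T\to\infty$, the field
\[
(2/T)^{1/3}\big\{\log\cZ(Ts,2^{1/3}T^{2/3}x;Tt,2^{1/3}T^{2/3}y)+(t-s)T/24\big\}
\]
converges in law to $\mathcal L$, locally uniformly on $\{s<t\}$. The law of $\mathcal L(0,0;1,0)$ is GUE Tracy--Widom \cite{DOV}.
\end{enumerate}
We take $\cZ$ independent of the clocks, and compare $K^\beta$ with
\begin{equation}\label{eq:Z}
Z_{s,t}(x,y):=\sigma^2\cZ\big(\sigma^4s,\sigma^2(x-vs);\sigma^4t,\sigma^2(y-vt)\big).
\end{equation}
This is the propagator of an SHE with drift $v$ and noise $\sigma\xi$, where from now on $\xi$ denotes the rescaled and sheared white noise. Its mean is $\g_{t-s}(y-x)$, where $\g_r$ is the Gaussian density with mean $vr$ and variance $r$. The mean of $K^\beta_{s,t}(x,y)$ is $\qq_{t-s}(y-x)$, where $\qq_r:=\vartheta_r\pp_r$ is the kernel of the walk with jump rates $e^{\pm\beta}/2$.

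We need the local central limit theorem with exponential tails. For each $A>0$, uniformly in $\beta\in[0,1]$,
\begin{align}
|\nabla^j\qq_r(n)|&\le C_A(1+r)^{-(1+j)/2}e^{-A|n-vr|/\sqrt{1+r}},&& r\ge0,\ j=0,1,\label{eq:hk}\\
|\qq_r(n)-\g_r(y)|&\le C_A(r^{-1/2}+\beta^2)\,r^{-1/2}e^{-A|y-vr|/\sqrt r},&& r\ge1,\ |n-y|\le1.\label{eq:llt}
\end{align}
Both bounds follow by Fourier inversion of $\exp\{r\cosh(\beta+i\theta)-r\cosh\beta\}$, after moving the contour to $\operatorname{Im}\theta=\pm A/\sqrt{1+r}$ and $\pm A/\sqrt r$, respectively.

\subsection{Tame terminal data}
Let
\[
\omega(r):=\sqrt{(1+|r|)/\ell}+|r|/\ell .
\]
This function is subadditive. We call a measurable $f:\R\to(0,\infty)$ \emph{tame} if $|\log f(x)-\log f(y)|\le\omega(x-y)$ for all $x,y$. In that case
\begin{equation}\label{eq:tame}
\frac{f(y)}{f(x)}\lesssim e^{2|x-y|/\ell},\qquad
\Big|\frac{f(y)}{f(x)}-1\Big|\lesssim\sqrt{\frac{1+|x-y|}\ell}\;e^{2|x-y|/\ell}.
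\end{equation}

Fix a tame $f$ and a time block $[0,\tau]$ with $\tau\le m$. For $s\in[0,\tau]$, put
\[
f_s(x):=f(x+v(\tau-s)),\qquad \bar w_s(x):=\sum_y\qq_{\tau-s}(y-x)f(y),\qquad \bar z_s(x):=\int\g_{\tau-s}(y-x)f(y)\,\dd y .
\]
Subtracting $f_s(x)$ from $f(y)$ and using \eqref{eq:hk}--\eqref{eq:tame}, we get
\begin{equation}\label{eq:bar}
\bar w_s\asymp f_s,\quad \bar z_s\asymp f_s,\quad
|\nabla\bar w_s|\lesssim\frac{\ell^{-1/2}f_s}{(1+\tau-s)^{1/4}},\quad
|\bar z_s(x)-\bar w_s(\lfloor x\rfloor)|\lesssim\ell^{-1/2}f_s(x).
\end{equation}
Moreover, $f_{s+r}(y)\lesssim f_s(x)e^{2|y-x-vr|/\ell}$.

The function $z_s:=Z_{s,\tau}f$ solves the first equation below. We define the \emph{lattice SHE} $w$ as the solution of the second:
\begin{align*}
z_s(x)&=\bar z_s(x)+\sigma\int_s^\tau\!\!\int\g_{r-s}(y-x)\,z_r(y)\,\xi(\dd r,\dd y),\\
w_s(x)&=\bar w_s(x)+\sigma\int_s^\tau\sum_y\qq_{r-s}(y-x)\,w_r(y)\,\xi(\dd r,[y,y+1)).
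\end{align*}
The integrals are backward It\^o integrals. For $s\le\tau-\beta^{-4}$, let $\tilde w_s$ be the conditional expectation of $w_s$ given the noise after time $s+\beta^{-4}$.

\begin{lemma}\label{le:gauss}
Uniformly in $s$ and in the space variable:
\begin{enumerate}[(a)]
\item $\|z_s-\bar z_s\|_p\lesssim\beta^{\eps/2}f_s$ and $\|w_s-\bar w_s\|_p\lesssim\beta^{\eps/2}f_s$;
\item $\|\nabla w_s\|_p\lesssim\ell^{-1/2}f_s$;
\item $\|w_s-\tilde w_s\|_p\lesssim\beta f_s$, $\ \|\nabla(w_s-\tilde w_s)\|_p\lesssim\beta^2f_s$, and $\|\nabla\tilde w_s\|_p\lesssim\beta\ell^{-1/2}f_s$;
\item $\|z_s(x)-w_s(\lfloor x\rfloor)\|_2\lesssim\ell^{-1/2}f_s(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\|w_r(y)\|_p\le Af_r(y)$ for all $r,y$. Consider the part of the stochastic integral for $\nabla^jw_s(x)$, $j=0,1$, in which $r-s$ ranges over an interval $I$. By the Burkholder and Minkowski inequalities and \eqref{eq:hk}, its squared $L^p$ norm is at most a constant times
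\begin{equation}\label{eq:BDG}
\sigma^2A^2f_s(x)^2\int_I(1+r)^{-1/2-j}\,\dd r .
\end{equation}
For $j=0$ this is $\lesssim\beta^\eps A^2f_s(x)^2$. So Picard iteration converges, $A\lesssim1$, and (a) holds for $w$. The proof for $z$ is the same. Claims (b) and (c) follow from \eqref{eq:bar} and \eqref{eq:BDG}, splitting the integral at $r-s=\beta^{-4}$ for (c).

For (d), let $A'<\infty$ be the supremum of $\|z_s(x)-w_s(\lfloor x\rfloor)\|_2/f_s(x)$. Subtract the two equations and use It\^o's isometry. By \eqref{eq:llt} and \eqref{eq:bar},
\[
A'^2\lesssim\ell^{-1}+\sigma^2\Big(1+\int_1^m(r^{-1}+\beta^4)r^{-1/2}\dd r\Big)+\sigma^2\ell A'^2\lesssim\ell^{-1}+\beta^\eps A'^2 .\qedhere
\]
\end{proof}

\section{Estimates for the averaging process}\label{sec:avg}

\subsection{Point initial data}

\begin{lemma}\label{le:energy}
There is $c_0>0$ such that, for $\beta\le c_0$ and $S\le c_0\beta^{-8}$,
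\begin{equation}\label{eq:energy}
\int_0^S\E\sum_x\vartheta_s(x)^2\big\{(\nabla\eta_s(x))^2+\beta^2\eta_s(x)^2\big\}\,\dd s\lesssim1+\beta^2\sqrt S .
\end{equation}
If also $S\ge1$, then
\begin{equation}\label{eq:local}
\sup_y\|K^\beta_{0,S}(0,y)-\qq_S(y)\|_2\lesssim S^{-1/2}\big(S^{-1/4}+\beta^2S^{1/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_t=\vartheta_t\eta_t$ and $\nabla_\beta u(x)=e^{-\beta/2}u(x+1)-e^{\beta/2}u(x)$. Then $\nabla_\beta u_t(x)=\vartheta_t(x+\frac12)\nabla\eta_t(x)$. If $\mathsf n_r(x)$ is the compensated clock of the bond $\{x,x+1\}$, Duhamel's formula reads
\[
u_t(y)=\qq_t(y)+\frac12\int_0^t\sum_x\nabla_\beta\qq_{t-r}(y-x-1)\,\nabla_\beta u_{r-}(x)\,\dd\mathsf n_r(x).
\]
The functions $b(t)=\E|\nabla_\beta u_t|_2^2$ and $e(t)=\E|u_t-\qq_t|_2^2$ are locally bounded, because $\eta_t^2\le\eta_t$. With $*$ denoting convolution in time, they satisfy
\[
b=|\nabla_\beta\qq|_2^2+\tfrac14|\nabla_\beta^2\qq|_2^2*b,\qquad e=\tfrac14|\nabla_\beta\qq|_2^2*b .
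\]
By Plancherel's identity, with $\mathfrak c=\cosh\beta$,
\[
|\nabla_\beta^j\qq_r|_2^2=\frac1{2\pi}\int_{-\pi}^\pi(2\mathfrak c-2\cos\theta)^je^{-2r\mathfrak c(1-\cos\theta)}\dd\theta .
\]
Write $\mathfrak c-\cos\theta=(1-\cos\theta)+(\mathfrak c-1)$ and integrate in $r$. This gives $\int_0^S|\qq|_2^2\lesssim\sqrt S$ and
\[
\int_0^S|\nabla_\beta\qq|_2^2\lesssim1+\beta^2\sqrt S,\qquad
\frac14\int_0^S|\nabla_\beta^2\qq|_2^2\le\frac12+C\beta^2+C\beta^4\sqrt S\le\frac34 .
\]
Hence $\int_0^Sb\lesssim1+\beta^2\sqrt S$ and $\int_0^Se\lesssim1+\beta^4S$, which imply \eqref{eq:energy}.

The bound on $\int_0^Se$ also provides $s\in[S/3,2S/3]$ with $e(s)+e(S-s)\lesssim S^{-1}+\beta^4$. Now $K^\beta_{0,S}(0,y)-\qq_S(y)$ equals
\[
\big\la u_s-\qq_s,\,K^\beta_{s,S}(\cdot,y)\big\ra+\big\la\qq_s,\,K^\beta_{s,S}(\cdot,y)-\qq_{S-s}(y-\cdot)\big\ra .
\]
By Cauchy--Schwarz, independence and translation invariance, its second moment is $\lesssim(S^{-1}+\beta^4)S^{-1/2}$. This gives \eqref{eq:local}.
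\end{proof}

\begin{lemma}\label{le:nash}
For $r=\beta^{-2}$, we have $\E\sup_y\big(\eta_r(y)e^{2\beta|y|}\big)^p\lesssim\beta^{p-1}$.
\end{lemma}

\begin{proof}
Let $h=\eta_t^{p/2}$ and $Y(t)=\E|h|_2^2$. For $a,b\ge0$,
\[
a^p+b^p-2\Big(\frac{a+b}2\Big)^p\ge c_p(a^{p/2}-b^{p/2})^2,
\]
so $Y'\le-c_p\E|\nabla h|_2^2$. Since $\sum_x\eta_t(x)=1$, we have $|h|_2^{2p/(p-1)}\le\max h^2\le2|h|_2|\nabla h|_2$. Jensen's inequality yields $Y'\le-cY^{(p+1)/(p-1)}$, and so $Y(t)\lesssim t^{-(p-1)/2}$. Using this with $2p-1$ in place of $p$,
\[
\E\sum_y\eta_r(y)^pe^{2p\beta|y|}\le\Big(\E\sum_y\eta_r(y)^{2p-1}\Big)^{1/2}\Big(\sum_y\pp_r(y)e^{4p\beta|y|}\Big)^{1/2}\lesssim\beta^{p-1}.\qedhere
\]
\end{proof}

\subsection{General initial data}
Return to the block $[0,\tau]$ with tame terminal function $f$. Let $u_0\ge0$ be finitely supported on $\Z$, and normalized so that $\la u_0,\bar w_0\ra=1$. In this subsection and in Section \ref{sec:block}, $\eta$ denotes the averaging process started from $u_0/\vartheta_0$, so that $u_s:=u_0K^\beta_{0,s}=\vartheta_s\eta_s$. Its filtration is $\cF_s$. Put $\bar V_s:=\vartheta_s\bar w_s$ and
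\[
\mu_s:=\eta_s\bar V_s,\qquad \gamma_s:=|\nabla\eta_s|\,\bar V_s,\qquad M_s:=\sum_x\mu_s(x),\qquad \cE_s:=|\gamma_s|_2^2+\beta^2|\mu_s|_2^2 .
\]
Then $M_s=\E[\la u_\tau,f\ra\mid\cF_s]$ is a positive martingale with $M_0=1$. By \eqref{eq:bar}, $|\nabla\bar V_s|\lesssim\beta\bar V_s$. In particular, $\gamma_s(x)\lesssim\mu_s(x)+\mu_s(x+1)$.

\begin{lemma}\label{le:apriori}
Uniformly in $u_0$, $f$ and $\tau\le m$:
\begin{enumerate}[(a)]
\item for every stopping time $\rho\le\tau$ and every $S>0$,
\[
\E\Big[\int_\rho^{(\rho+S)\wedge\tau}\cE_s\,\dd s\,\Big|\,\cF_\rho\Big]\lesssim(1+\beta^2\sqrt S)M_\rho^2;
\]
\item $\|\sup_se^{|\log M_s|}-1\|_p\lesssim\beta^{\eps/4}$, and $\|e^{|\log M'|}-1\|_p\lesssim\beta^{\eps/4}$ for $M':=\la u_0,z_0\ra/\la u_0,\bar z_0\ra$;
\item $\P(\max_x\mu_s(x)>\beta^{1-\eps})\lesssim\beta^p$ for $\beta^{-2}\le s\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
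(a) For $r\le m$, \eqref{eq:tame} and \eqref{eq:bar} give
\begin{equation}\label{eq:ratio}
\frac{\bar V_{s+r}(x+y)}{\bar V_s(x)}\lesssim\vartheta^\beta_r(y)\,e^{2|y-vr|/\ell}\lesssim\vartheta_r^{\beta+2/\ell}(y)+\vartheta_r^{\beta-2/\ell}(y).
\end{equation}
Write $\eta_{\rho+r}=\sum_x\eta_\rho(x)K_{\rho,\rho+r}(x,\cdot)$. The claim follows from the strong Markov property, Minkowski's inequality, and \eqref{eq:energy} with tilts $\beta\pm2/\ell$.

(b) A ring of the bond $\{x,x+1\}$ changes $M$ by $-\frac12\nabla\eta(x)\nabla\bar V(x)$. So the jumps of $\log M$ are $O(\beta)$, and (a) gives
\begin{equation}\label{eq:bmo}
\E[(M_\tau-M_\rho)^2\mid\cF_\rho]\lesssim\beta^2(1+\beta^2\ell)M_\rho^2\lesssim\beta^\eps M_\rho^2 .
\end{equation}
We iterate this as in the John--Nirenberg inequality. Let $\rho_0=0$, and let $\rho_{j+1}$ be the first time after $\rho_j$ at which $\log M$ has moved by at least $\beta^{\eps/4}$. By \eqref{eq:bmo} and Doob's inequality, $\P(\rho_j\le\tau)\le(C\beta^{\eps/2})^j$. On $\{\rho_j>\tau\}$ we have $\sup_s|\log M_s|\le2j\beta^{\eps/4}$. This proves the first bound. For the second, apply the same argument to the continuous martingale $\la u_0Z_{0,s},\bar z_s\ra$. It satisfies \eqref{eq:bmo} by Lemma \ref{le:gauss}(a) and Minkowski's inequality.

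(c) Let $r=\beta^{-2}$. By \eqref{eq:ratio},
\[
\max_y\mu_s(y)\lesssim\sum_x\mu_{s-r}(x)\,\sup_yK_{s-r,s}(x,y)e^{2\beta|y-x|}.
\]
The suprema are independent of $\cF_{s-r}$. So Minkowski's inequality, Lemma \ref{le:nash} and (b) give $\E\max_y\mu_s(y)^p\lesssim\beta^{p-1}$. Since $p$ is arbitrary, Markov's inequality concludes the proof.
\end{proof}

\section{Comparison on one block}\label{sec:block}

For a bounded $\Phi\in C^4(\R^k)$, let $[\Phi]$ be the largest supremum norm among its partial derivatives of orders one to four.

\begin{proposition}\label{pr:block}
Let $\tau\le m$. For $1\le j\le k$, let $f^j$ be tame, and let $u^j_0\ge0$ be nonzero and finitely supported on $\Z$. Then
\[
\Big|\E\Phi\big((\log\la u_0^j,K^\beta_{0,\tau}f^j\ra)_j\big)-\E\Phi\big((\log\la u_0^j,Z_{0,\tau}f^j\ra)_j\big)\Big|\lesssim[\Phi]\,\ell^{-1/2}.
\]
\end{proposition}

\begin{proof}
We add a superscript $j$ to the objects of Sections \ref{sec:SHE} and \ref{sec:avg}. Translating and rescaling $\Phi$ and subtracting a constant, we may assume that $\la u_0^j,\bar w_0^j\ra=1$, $\Phi(0)=0$ and $[\Phi]\le1$.

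\smallskip\noindent\emph{Step 1. Reduction to the lattice SHE.}
Choose $\Psi:\R^k\to\R$ with $\|\Psi\|_{C^4}\lesssim1$ and $\Psi(S)=\Phi(\log S^1,\dots,\log S^k)$ on $[\frac12,2]^k$. By Lemma \ref{le:apriori}(b) and \eqref{eq:bar}, replacing $\Phi\circ\log$ by $\Psi$ changes both expectations by $O(\beta^2)$. By Lemma \ref{le:gauss}(d), replacing $z_0^j$ by $w_0^j$ then costs $O(\ell^{-1/2})$. Set
\[
V^j_s:=\vartheta_sw_s^j,\qquad S^j_s:=\la\eta^j_s,V^j_s\ra=\la u_s^j,w^j_s\ra .
\]
It remains to prove
\begin{equation}\label{eq:goal}
|\E\Psi(S_\tau)-\E\Psi(S_0)|\lesssim\beta^2 .
\end{equation}

\smallskip\noindent\emph{Step 2. The corrector.}
The processes $\eta$ and $V$ are independent. Run backwards in time, $V$ is a diffusion with drift $\frac12\Delta V$ and noise $\sigma V$. Let $\mathsf d_x$ denote the change in a function when all the $\eta^j$ are averaged on $\{x,x+1\}$. For the functions $F$ below, the formulas of Dynkin and It\^o give $\frac{\dd}{\dd s}\E F(\eta_s,V_s)=\E\sA F(\eta_s,V_s)$, where
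\[
\sA=\sum_x\mathsf d_x-\frac12\sum_{x,j}\Delta V^j(x)\,\partial_{V^j(x)}-\frac{\sigma^2}2\sum_{x,i,j}V^i(x)V^j(x)\,\partial_{V^i(x)}\partial_{V^j(x)} .
\]
Integrability holds because the support of $\eta$ spreads at Poisson speed, while the moments of $V(x)$ grow at most exponentially in $x$.

Put
\[
J^j_x:=\mathsf d_xS^j=-\tfrac12\nabla\eta^j(x)\nabla V^j(x),\qquad Q^{ij}:=\sum_x(\eta^i\eta^jV^iV^j)(x).
\]
Since $\sum_xJ^j_x=\frac12\la\eta^j,\Delta V^j\ra$, the first-order terms in $\sA\Psi(S)$ cancel. With subscripts on $\Psi$ denoting derivatives,
\begin{equation}\label{eq:APsi}
\sA\Psi(S)=\frac12\sum_{i,j}\Psi_{ij}(S)\Big\{\sum_xJ_x^iJ_x^j-\sigma^2Q^{ij}\Big\}+O\Big(\sum_x|J_x|^3\Big).
\end{equation}
Fix $i,j$, and abbreviate $Q=Q^{ij}$ and
\[
\pi=\eta^i\eta^j,\qquad \Pi=V^iV^j,\qquad G=\nabla\eta^i\,\nabla\eta^j,\qquad \Gamma=\nabla V^i\,\nabla V^j .
\]
After a ring of $\{x,x+1\}$, the value of $\pi$ at both endpoints is $\frac12(\pi(x)+\pi(x+1))-\frac14G(x)$. Therefore
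\begin{equation}\label{eq:dQ}
\mathsf d_xQ=-\tfrac12\nabla\pi(x)\nabla\Pi(x)-\tfrac14G(x)\big(\Pi(x)+\Pi(x+1)\big).
\end{equation}
Sum by parts and use $(\Delta\Pi-V^i\Delta V^j-V^j\Delta V^i)(x)=\Gamma(x)+\Gamma(x-1)$. We obtain the exact identity
\[
\sA Q=\frac12\sum_x\pi(x)\big(\Gamma(x)+\Gamma(x-1)\big)-\frac14\sum_xG(x)\big(\Pi(x)+\Pi(x+1)\big)-\sigma^2Q .
\]
Define
\[
R(x):=\Gamma(x)-\frac{\beta^2}2\big(\Pi(x)+\Pi(x+1)\big),\qquad R'(x):=\Gamma(x)+\Gamma(x-1)-2\beta^2\Pi(x).
\]
Then
\begin{equation}\label{eq:key}
\sum_xJ^i_xJ_x^j-\sigma^2Q+\frac{\beta^2}2\sA Q=\frac14\la G,R\ra+\frac{\beta^2}4\la\pi,R'\ra+\Big(\frac{\beta^4}2-\sigma^2-\frac{\beta^2\sigma^2}2\Big)Q .
\end{equation}
The last coefficient is $O(\beta^6)$; this is where the value of $\sigma$ is used. In view of \eqref{eq:APsi} and \eqref{eq:key}, we work with
\[
F:=\Psi(S)+\frac{\beta^2}4\sum_{i,j}\Psi_{ij}(S)\,Q^{ij}.
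\]

\smallskip\noindent\emph{Step 3. The terms $R$ and $R'$.}
In this step and the next, we condition on the clocks, and write $\E_\xi$ and $\|\cdot\|_p$ for averages over the white noise only. Let $\mu,\gamma,M,\cE$ be the sums over $j$ of $\mu^j_s,\gamma^j_s,M^j_s,\cE^j_s$, and let $\mu^*=\max_x\mu(x)$. We claim that
\begin{equation}\label{eq:R}
\big|\E_\xi[\Psi_{ij}(S)R(x)]\big|+\big|\E_\xi[\Psi_{ij}(S)R'(x)]\big|\lesssim(1+M)\,\theta_s\,\bar V^i(x)\bar V^j(x),
\end{equation}
where $\theta_s:=\ell^{-1}+\beta\ell^{-1/2}\ind_{\{s>\tau-\beta^{-4}\}}$.

Substitute $V=\vartheta_sw$, and express $w(x\pm1)$ through $w(x)$ and $\nabla w$. After division by $\vartheta_s(x)^2$, the coefficients of $w^i(x)w^j(x)$ in $R(x)$ and $R'(x)$ are, respectively,
\[
(e^\beta-1)^2-\tfrac{\beta^2}2(1+e^{2\beta})\qquad\text{and}\qquad(e^\beta-1)^2+(1-e^{-\beta})^2-2\beta^2 .
\]
Both are $O(\beta^4)$. The other terms are products of two gradients, with bounded coefficients, and terms $w^i(x)\nabla w^j(x')$ or $w^j(x)\nabla w^i(x')$ with $x'\in\{x-1,x\}$ and coefficients $O(\beta)$. By Lemma \ref{le:gauss}(a),(b), these two kinds are of relative size $\ell^{-1}$ and $\beta\ell^{-1/2}$. This proves \eqref{eq:R} for $s>\tau-\beta^{-4}$.

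For $s\le\tau-\beta^{-4}$, we gain a factor $\beta$ in the terms with one gradient. Let $\zeta=w-\tilde w$ and $\tilde S^j=\la u^j_s,\tilde w^j_s\ra$. Since $\zeta$ is centered given the noise after time $s+\beta^{-4}$,
\[
\E_\xi[\Psi_{ij}(S)w^i\nabla w^j]=\E_\xi\big[\Psi_{ij}(S)\,(w^i\nabla\tilde w^j+\zeta^i\nabla\zeta^j)\big]+\E_\xi\big[(\Psi_{ij}(S)-\Psi_{ij}(\tilde S))\,\tilde w^i\nabla\zeta^j\big].
\]
Lemma \ref{le:gauss}(c) gives $\|S-\tilde S\|_p\lesssim\beta M$, and bounds the right-hand side by $C(1+M)\beta\ell^{-1/2}\bar w^i\bar w^j$. As $\beta^2\ell^{-1/2}\le\ell^{-1}$, \eqref{eq:R} follows.

\smallskip\noindent\emph{Step 4. The remaining terms.}
Lemma \ref{le:gauss} gives $\|V^j\|_p\lesssim\bar V^j$ and $\|\nabla V^j\|_p\lesssim\beta\bar V^j$. Together with \eqref{eq:dQ}, this implies
\[
\|J_x\|_p\lesssim\beta\gamma(x),\qquad\|Q^{ij}\|_p\lesssim|\mu|_2^2\le M^2,\qquad\|\mathsf d_xQ^{ij}\|_p\lesssim\mu^*\gamma(x),\qquad\gamma(x)\lesssim\mu^* .
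\]
So the remainder in \eqref{eq:APsi} has $\E_\xi$-mean $O(\beta^3\mu^*\cE)$. Next, by the product rule,
\[
\sA(\Psi_{ij}Q)-\Psi_{ij}\sA Q=Q\,\sA\Psi_{ij}+\sum_x\mathsf d_x\Psi_{ij}\,\mathsf d_xQ-2\sigma^2\sum_{x,l}\Psi_{ijl}\,(\eta^lV^l\pi\Pi)(x).
\]
As in \eqref{eq:APsi}, $|\sA\Psi_{ij}|\lesssim\sum_x|J_x|^2+\sigma^2\sum_lQ^{ll}$. After multiplication by $\beta^2$, the three terms on the right therefore have $\E_\xi$-means $O(\beta^4M^2\cE)$, $O(\beta^3\mu^*\cE)$ and $O(\beta^4M\cE)$. Combining this with \eqref{eq:APsi}, \eqref{eq:key} and \eqref{eq:R}, we get
\begin{equation}\label{eq:AF}
|\E_\xi\,\sA F|\lesssim(1+M)^2(\theta_s+\beta^3\mu^*)\,\cE .
\end{equation}

\smallskip\noindent\emph{Step 5. Integration in time.}
Call a time $s$ good if $M\le2k$ and, in case $s\ge\beta^{-2}$, also $\mu^*\le k\beta^{1-\eps}$. By Lemma \ref{le:apriori}(b),(c), each $s$ is good except with probability $O(\beta^p)$, for every $p$. The right-hand side of \eqref{eq:AF} is always $O((1+M)^5)$, and $M$ has bounded moments. Hence the bad times contribute $O(\beta^2)$ to $\int_0^\tau\E|\E_\xi\sA F|\,\dd s$.

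At good times, the right-hand side of \eqref{eq:AF} is at most a constant times
\[
\big(\ell^{-1}+\beta^2\ind_{\{s<\beta^{-2}\}}+\beta^2\ind_{\{s>\tau-\beta^{-4}\}}\big)\,\cE .
\]
By Lemma \ref{le:apriori}(a),(b), the integral of $\E\cE$ is $O(\beta^2\ell)$ over the block, and $O(1)$ over any interval of length $\beta^{-4}$. So $\E F$ changes by $O(\beta^2)$ between times $0$ and $\tau$. Finally, $\E|F-\Psi(S)|\lesssim\beta^2\E M^2\lesssim\beta^2$ at both times. This proves \eqref{eq:goal}.
\end{proof}

\section{Comparison over long times}\label{sec:long}

From now on, $B$ and $B^j$ denote two-sided Brownian motions with variance $\sigma^2$ per unit length, independent of the clocks and of $\xi$. The $B^j$ may have any joint law.

\begin{theorem}\label{th:comp}
For $1\le j\le k$, let $0\le s_j<t_j\le N'$, $x_j\in\Z$, and $f^j=e^{B^j+\varphi^j}$, where $\varphi^j$ is deterministic with Lipschitz constant at most $1/(4\ell)$. Assume that all the $\varphi^j$ are affine, or that $\log N'\le\beta^{-\eps/2}$. Then
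\[
\Big|\E\Phi\big((\log K^\beta_{s_j,t_j}f^j(x_j))_j\big)-\E\Phi\big((\log Z_{s_j,t_j}f^j(x_j))_j\big)\Big|\lesssim[\Phi]\,\beta^{2-3\eps}(1+\sigma^4N').
\]
\end{theorem}

Solutions of the SHE are not tame on the whole line. We therefore replace a positive continuous function $z$ by its envelope
\[
\hat z(x):=\max\Big\{z(x),\ \sup_yz(y)e^{-\omega(x-y)}\Big\},
\]
which is tame when it is finite. The next lemma shows that this costs very little. We drop the index $j$ in it.

\begin{lemma}\label{le:env}
In the setting of Theorem \ref{th:comp}, let $s\le r'<r\le t$ with $r-r'\le m$. Let $z=Z_{r,t}f$, and let $u$ be either $K^\beta_{s,r}(x,\cdot)$ or $K^\beta_{s,r'}(x,\cdot)Z_{r',r}$. Then $\hat z$ is almost surely finite, and
\[
0\le\E\log\frac{\la u,\hat z\ra}{\la u,z\ra}\lesssim\beta^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Regularity of $z$.}
Let $f^\pm(y)=e^{B(y)\pm y/(4\ell)}$ and $z^\pm=Z_{r,t}f^\pm$. The ratios $f^+/f$ and $f/f^-$ are nondecreasing. By the inequality in (S1), so are $z^+/z$ and $z/z^-$. By (S2), the increments of $\log z$ thus lie between those of $B^-(y)-y/(4\ell)$ and $B^+(y)+y/(4\ell)$, for two Brownian motions $B^\pm$ of variance $\sigma^2$. If $\varphi$ is affine, then $\log z$ is itself a Brownian motion with drift, and we let $B^+=B^-$ be its driftless part.

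For $n\ge0$, let $O^\pm_n(y)$ be the oscillation of $B^\pm$ on $I_n(y):=[\lfloor y\rfloor-2^n,\lfloor y\rfloor+1+2^n]$. Put $a_n=2^n/\ell$, $\delta_n=\frac14(\sqrt{a_n}+a_n)$, and
\[
\Xi(y):=\sum_\pm\sum_{n\ge0}e^{O_n^\pm(y)}\ind\{O_n^\pm(y)>\delta_n\}.
\]
If $n\ge0$ is minimal with $|y-y'|\le2^n$, then $\delta_n+|y-y'|/(4\ell)\le\omega(y-y')$. Hence
\begin{equation}\label{eq:Xi}
|\log z(y')-\log z(y)|\le\omega(y-y')+\log(1+\Xi(y))\qquad\text{for all }y,y',
\end{equation}
and in particular $\hat z\le(1+\Xi)z$. Since $\sigma^22^n\asymp\beta^\eps a_n$, Gaussian tail bounds give
\[
\P(O^\pm_n>\delta_n)\lesssim e^{-c\beta^{-\eps}(1+a_n)},\qquad\E e^{4O^\pm_n}\lesssim e^{C\beta^\eps a_n}.
\]
By Cauchy--Schwarz, with a smaller $c$,
\begin{equation}\label{eq:small}
\E\,\Xi(y)\le\sum_\pm\sum_n\E\big[e^{O^\pm_n}\big]\,\E\big[e^{2O^\pm_n}\ind\{O^\pm_n>\delta_n\}\big]\lesssim e^{-c\beta^{-\eps}}.
\end{equation}
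Let $\nu(\dd y)=z(y)u(\dd y)/\la u,z\ra$. It suffices to bound $\E\log\int(1+\Xi)\,\dd\nu$. Note that $u$ is independent of $(z,B^\pm)$.

\smallskip\noindent\emph{Step 2. Affine $\varphi$.}
Condition on $u$, fix $y$ and $n$, and write $O=O_n^+(y)$. Normalize $z$ so that $z(y)=1$. Obtain $z^\circ$ from $z$ by setting the increments of $B^+$ inside $I_n(y)$ to zero, again with $z^\circ(y)=1$. Then $z^\circ$ is independent of $O$, and $e^{-O}\le z/z^\circ\le e^O$ everywhere. Thus, for any function $h\ge0$,
\[
\E\Big[\frac{h(O)}{\la u,z\ra}\Big]\le\E\Big[\frac1{\la u,z^\circ\ra}\Big]\E[e^Oh(O)]\le\E\Big[\frac1{\la u,z\ra}\Big]\frac{\E[e^Oh(O)]}{\E[e^{-O}]}.
\]
Here $1/\la u,z\ra$ is the density of $\nu$ with respect to $u$ at $y$, and $1/\E[e^{-O}]\le\E[e^O]$. Integrate against $u(\dd y)$ and sum over $n$. This bounds $\E\int\Xi\,\dd\nu$ by the sum in \eqref{eq:small}.

\smallskip\noindent\emph{Step 3. General $\varphi$.}
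Let $y_0=x+v(r-s)$, $\phi(y)=e^{-|y-y_0|/\ell}$, and $L=\ell\beta^{-2}(1+N'/m)$. As $\Xi$ is constant on each $[n,n+1)$, we have
\[
1+\Xi\le(1+\Theta)\,\phi^{-\ell/L},\qquad\Theta:=\sum_{n\in\Z}\Xi(n)e^{-(|n-y_0|-1)/L}.
\]
By \eqref{eq:small} and the assumption on $N'$, $\E\Theta\lesssim Le^{-c\beta^{-\eps}}\lesssim\beta^2$. By Jensen's inequality,
\[
\log\int\phi^{-\ell/L}\dd\nu\le\frac\ell L\log\int\phi^{-1}\dd\nu .
\]
So it remains to show that $\E\log\int\phi^{-1}\dd\nu\lesssim1+N'/m$.

By \eqref{eq:Xi}, the ratio $z/z(y_0)$ lies between $c\,\phi^2/(1+\Xi(y_0))$ and $C(1+\Xi(y_0))\phi^{-2}$. Also, $\la u,\phi^2\ra\ge\la u,\phi\ra^2/\la u,1\ra$. Therefore
\[
\E\log\int\phi^{-1}\dd\nu\le C+\log\E\la u,\phi^{-3}\ra+\log\E\la u,1\ra-2\,\E\log\la u,\phi\ra .
\]
The exponential moments of $\qq$ and $\g$ bound the two middle terms by $C(1+N'/m)$. For the last term, cut $[s,r]$ into at most $2+N'/m$ blocks of length at most $m$, the last one being $[r',r]$. Let the center of the tame function $\phi$ move at speed $v$. By Lemma \ref{le:apriori}(b) and \eqref{eq:bar}, each block lowers the expected logarithm of the pairing by at most a constant. It starts at $0$, so the proof is complete.
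\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
Choose times $0=\tau_0<\dots<\tau_n=N'$, including all the $s_j$ and $t_j$, with gaps at most $m$ and $n\lesssim1+N'/m$. Let $r_{ij}$ be the point of $[s_j,t_j]$ closest to $\tau_i$, and set
\[
X_i^j:=\log\big\la K^\beta_{s_j,r_{ij}}(x_j,\cdot),\,Z_{r_{ij},t_j}f^j\big\ra .
\]
We have to compare $\E\Phi(X_0)$ with $\E\Phi(X_n)$.

Fix $i$. Condition on the clocks before $\tau_i$, the white noise after $\tau_{i+1}$, and the $B^j$. If $[\tau_i,\tau_{i+1}]\not\subset[s_j,t_j]$, then $X_i^j=X_{i+1}^j$ is determined by the conditioning. Otherwise,
\[
X_i^j=\log\la u^j,Z_{\tau_i,\tau_{i+1}}z^j\ra,\qquad X_{i+1}^j=\log\la u^j,K^\beta_{\tau_i,\tau_{i+1}}z^j\ra,
\]
where $u^j=K^\beta_{s_j,\tau_i}(x_j,\cdot)$ and $z^j=Z_{\tau_{i+1},t_j}f^j$ are determined by the conditioning, and $u^j$ has finite support.

By Lemma \ref{le:env}, replacing each $z^j$ by $\hat z^j$ changes $\E\Phi(X_i)$ and $\E\Phi(X_{i+1})$ by $O([\Phi]\beta^2)$. After this replacement, Proposition \ref{pr:block} applies conditionally. The total error is thus $\lesssim[\Phi]\ell^{-1/2}(1+N'/m)$, and $\ell^{-1/2}/m\lesssim\beta^{2-3\eps}\sigma^4$.
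\end{proof}

\section{From averages to single sites}\label{sec:point}

Theorem \ref{th:comp} concerns averages of $K^\beta$. To bound $K^\beta$ from below at one site, we show that mass can be moved to that site at a bounded cost per block.

\begin{lemma}\label{le:steer}
For every $\delta>0$ there is $C_\delta$ such that the following holds for all small enough $\beta$. Let $n\ge1$, $y\in\Z$, and $I=\{x:|x+v(n+1)m-y|\le n\ell/4\}$. Then, for every finitely supported $u\ge0$,
\[
\P\Big(uK^\beta_{0,(n+1)m}(y)\ge e^{-C_\delta n}\,\ell^{-1}u(I)\Big)\ge1-\delta .
\]
\end{lemma}

\begin{proof}
Assume that $u(I)>0$. Let $c_i=y-v(n+1-i)m$, $\phi_i(x)=e^{-|x-c_i|/\ell}$, and $K_i=K^\beta_{(i-1)m,im}$. Given the clocks, define a Markov chain as follows. The law of $Y_0$ is $u\ind_I/u(I)$, and step $i$ goes from $x$ to $x'$ with probability $K_i(x,x')\phi_i(x')/K_i\phi_i(x)$. The weight $u(Y_0)\prod_{i\le n}K_i(Y_{i-1},Y_i)$ of a path equals its probability times
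\begin{equation}\label{eq:weight}
u(I)\,\frac{\phi_0(Y_0)}{\phi_n(Y_n)}\prod_{i=1}^nW_i\ \ge\ u(I)\,e^{-n/4}\prod_{i=1}^nW_i,\qquad W_i:=\frac{K_i\phi_i(Y_{i-1})}{\phi_{i-1}(Y_{i-1})}.
\end{equation}

Consider the joint law of the clocks and the chain, under which $K_i$ is independent of $Y_{i-1}$. Lemma \ref{le:apriori}(b) gives $\E|\log W_i|\lesssim1$. Uniformly in $x$ as $\beta\to0$, it also gives
\[
\E\big[\phi_i(Y_i)^{-1}\mid Y_{i-1}=x\big]=\E\Big[\frac{K_i1(x)}{K_i\phi_i(x)}\Big]\le\frac{1+o(1)}{\E K_i\phi_i(x)}.
\]
Put $a=|x-c_{i-1}|/\ell$. Then $\E K_i\phi_i(x)=\E e^{-|a+G|}$, where $G$ or $-G$ is the centered and rescaled step of the walk $\qq_m$. So $G$ is asymptotically standard Gaussian. We have
\[
\E e^{-|a+G|}\ge e^{-a}\,\E[e^{-G};G\ge-a]\ge e^{1/3}e^{-a}
\]
for $a$ above an absolute constant, and $\E e^{-|a+G|}\gtrsim1$ for the other values of $a$. Hence
\[
\E[\phi_i(Y_i)^{-1}]\le e^{-1/4}\,\E[\phi_{i-1}(Y_{i-1})^{-1}]+C .
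\]
Since $\phi_0(Y_0)^{-1}\le e^{n/4}$, we conclude that $\E[\phi_n(Y_n)^{-1}]\lesssim1$.

By Markov's inequality, we can choose $C'=C'(\delta)$ so that the event
\[
\Big\{\sum_i|\log W_i|\le C'n,\quad |Y_n-c_n|\le C'\ell\Big\}
\]
has joint probability at least $1-\delta/4$. With probability at least $1-\delta/2$, its conditional probability given the clocks is then at least $1/2$. In that case, by \eqref{eq:weight}, the measure $uK^\beta_{0,nm}$ gives mass at least $\frac12u(I)e^{-(C'+1)n}$ to $I'=\{x:|x-c_n|\le C'\ell\}$.

For $x\in I'$, \eqref{eq:llt} gives $\qq_m(y-x)\ge c(\delta)/\ell$. By \eqref{eq:local}, $\|K_{n+1}(x,y)-\qq_m(y-x)\|_2\lesssim\beta^{\eps/2}/\ell$. Since $K_{n+1}$ is independent of $uK^\beta_{0,nm}$, Markov's inequality shows that
\[
uK^\beta_{0,(n+1)m}(y)\ge\frac{c(\delta)}{2\ell}\,uK^\beta_{0,nm}(I')
\]
with probability $1-o(1)$.
\end{proof}

\section{Proof of Theorems \ref{th:crit}, \ref{th:DL} and \ref{th:LLN}}\label{sec:proofs}

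In this section $(s,x;t,y)$ are microscopic coordinates, so that $t-s$ is of order $N$ and $x,y\in\Z$. They stand for any one of the finitely many points in the statement being proved. For $\kappa\in\{\frac14,\frac18\}$ and $s<r\le t$, let $c_r=y-v(t-r)$ and
\[
f_r^\kappa(y'):=\frac\kappa{2\ell}\exp\Big\{B(y'-c_r)-\frac{\kappa|y'-c_r|}\ell\Big\},\qquad B(0)=0 .
\]
These functions are admissible in Theorem \ref{th:comp} whenever $N$ is at most a fixed power of $1/v$. By \eqref{eq:Z},
\begin{equation}\label{eq:wedge}
\sigma^{-2}Z_{s,r}f_r^\kappa(x)=\int\cZ(\sigma^4s,x^*;\sigma^4r,y^*+h)\,\frac{\kappa^*}2e^{B^*(h)-\kappa^*|h|}\,\dd h .
\end{equation}
Here $x^*=\sigma^2(x-vs)$, $y^*=\sigma^2(y-vt)$, $B^*$ is a standard Brownian motion, and $\kappa^*=\kappa/(\sigma^2\ell)\to\infty$.

\begin{proof}[Proof of Theorem \ref{th:crit}]
Here $T=1/4$ and $\sigma^{-2}=2N^{1/2}$. Let $f=f_t^{1/4}$. By \eqref{eq:wedge}, the continuity of $\cZ$ and the almost sure finiteness of $\int\cZ e^{B^*}$, the variables $N^{1/2}Z_{s,t}f(x)$ converge jointly in law to the claimed limit. The limit is positive, so Theorem \ref{th:comp} shows that the same holds for $N^{1/2}K^\beta_{s,t}f(x)$. It remains to check that
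\begin{equation}\label{eq:L1}
N^{1/2}\,\E\big|K^\beta_{s,t}f(x)-K^\beta_{s,t}(x,y)\big|\longrightarrow0 .
\end{equation}

Let $S=\alpha N$, with $\alpha>0$ small and fixed. By \eqref{eq:local}, $\E|K^\beta_{0,S}(0,x')-\qq_S(x')|$ is at most $C\alpha^{1/4}S^{-1/2}$ for large $N$. It is also at most $2\qq_S(x')$. Take the geometric mean of the two bounds and use \eqref{eq:hk}. This gives
\[
\sum_{x'}\E|K^\beta_{0,S}(0,x')-\qq_S(x')|\lesssim\alpha^{1/8}.
\]
Moreover, $\sum_{x'}|\qq_S(y'-x')-\qq_S(y-x')|\lesssim|y-y'|/\sqrt S$. Decompose $K^\beta_{s,t}$ at time $t-S$, and note that $\E K^\beta_{s,t-S}\le CN^{-1/2}$. For all $y'\in\Z$, we obtain
\[
N^{1/2}\,\E|K^\beta_{s,t}(x,y')-K^\beta_{s,t}(x,y)|\le C\Big(\alpha^{1/8}+\frac{|y-y'|}{\sqrt{\alpha N}}\Big).
\]
The function $f$ is independent of the clocks. Since $\sigma^2\ell\to0$, we have $\sum_{y'}f(y')\to1$ in $L^1$ and $\sum_{y'}|y-y'|\,\E f(y')\lesssim\ell=o(\sqrt N)$. Summing against $f$, then letting $N\to\infty$ and $\alpha\to0$, proves \eqref{eq:L1}.
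\end{proof}

\begin{proof}[Proof of Theorem \ref{th:DL} and of \eqref{eq:rate}]
Assume only that $v\to0$, $T\to\infty$, and that $N$ is at most a fixed power of $1/v$. Set
\[
\Lambda:=T^{1/3}+v^{2-4\eps}T .
\]
We will show that the two random vectors with coordinates
\begin{equation}\label{eq:two}
\frac{\log(\sigma^{-2}K^\beta_{s,t}(x,y))+\sigma^4(t-s)/24}\Lambda\qquad\text{and}\qquad\frac{\log(\sigma^{-2}Z_{s,t}(x,y))+\sigma^4(t-s)/24}\Lambda
\end{equation}
have the same limits in law along subsequences. The second vector is tight by (S4).

\smallskip\noindent\emph{Step 1. The SHE side.}
If $t-r=o(N)$, then
\begin{equation}\label{eq:SHEside}
\log Z_{s,r}f^\kappa_r(x)=\log Z_{s,t}(x,y)+\frac{\sigma^4(t-r)}{24}+o_\P(T^{1/3}).
\end{equation}
To see this, split the integral \eqref{eq:wedge} at $|h|=\alpha T^{2/3}$. On the inner part, $\frac{\kappa^*}2e^{-\kappa^*|h|}$ has mass $1-o(1)$. There, by (S4) and Brownian scaling,
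\[
T^{-1/3}\sup_h\Big|\log\cZ(\sigma^4s,x^*;\sigma^4r,y^*+h)+B^*(h)-\log\cZ(\sigma^4s,x^*;\sigma^4t,y^*)-\frac{\sigma^4(t-r)}{24}\Big|
\]
vanishes in probability as $N\to\infty$ and then $\alpha\to0$. For large $N$, the outer part is at most $e^{-\alpha T^{2/3}}\int\cZ e^{B^*}$. Since $x^*-y^*=O(T^{2/3})$, (S3) shows that the logarithm of this bound is
\[
-\alpha T^{2/3}-\sigma^4(r-s)/24+O_\P(T^{1/3}).
\]
So the outer part is negligible compared with the inner one, and \eqref{eq:SHEside} follows.

\smallskip\noindent\emph{Step 2. Comparison.}
Fix $\alpha>0$, and let $n=\lceil\alpha\Lambda\rceil$, $r_1=t-(n+1)m$ and $r_2=t-m$. Then $\sigma^4(t-r_1)\lesssim n\beta^{2\eps}=o(\Lambda)$, and $\Lambda=o(T)$. Define
\[
A_1:=\log K^\beta_{s,r_1}f^{1/4}_{r_1}(x),\qquad A_1':=\log K^\beta_{s,r_1}f^{1/8}_{r_1}(x),\qquad A_2:=\log K^\beta_{s,r_2}f^{1/4}_{r_2}(x).
\]
Apply Theorem \ref{th:comp} to all these variables jointly, with test functions that vary on the scale $\Lambda$. The error is $O(\beta^{2-3\eps}T/\Lambda)=O(\beta^\eps)$. By \eqref{eq:SHEside}, it follows that $A_1$, $A_1'$ and $A_2$ differ by $o_\P(\Lambda)$. It also follows that the second vector in \eqref{eq:two} has the same subsequential limits as the vector obtained from it on replacing $Z_{s,t}(x,y)$ by $e^{A_2}$. So it suffices to prove
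\begin{equation}\label{eq:point}
\log K^\beta_{s,t}(x,y)=A_2+o_\P(\Lambda).
\end{equation}

\smallskip\noindent\emph{Step 3. Proof of \eqref{eq:point}.}
With probability tending to one, $|B(h)|\le1+|h|/(8\ell)$ for all $h$. On this event, $f^{1/4}_r\lesssim1/\ell$, and \eqref{eq:hk} gives $\qq_m(y-\cdot)\lesssim f^{1/4}_{r_2}$. Markov's inequality, conditionally on $B$ and the clocks before time $r_2$, then yields
\[
\log K^\beta_{s,t}(x,y)\le A_2+O_\P(1).
\]

For the lower bound, let $I=\{y':|y'-c_{r_1}|\le n\ell/4\}$. Outside $I$ we have $f^{1/4}_{r_1}\le2e^{-n/32}f^{1/8}_{r_1}$. Since $A_1'-A_1=o_\P(n)$, with probability tending to one at least half of $e^{A_1}$ comes from $I$. In that case $\ell^{-1}K^\beta_{s,r_1}(x,I)\gtrsim e^{A_1}$. By Lemma \ref{le:steer}, for any $\delta'>0$,
\[
\log K^\beta_{s,t}(x,y)\ge A_1-C-C_{\delta'}n\ge A_2-2C_{\delta'}\alpha\Lambda
\]
with probability at least $1-\delta'-o(1)$. Neither $A_2$ nor $C_{\delta'}$ depends on $\alpha$. Letting $\alpha\to0$ and then $\delta'\to0$ proves \eqref{eq:point}.

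\smallskip\noindent\emph{Step 4. Conclusion.}
If $T\le v^{-3+\delta}$, then $N\le4v^{-11}$, and any $\eps<\delta/6$ gives $\Lambda\sim T^{1/3}$. The convergence to the directed landscape then follows from (S4).

If $x_N=vN$ is an integer, \eqref{eq:llt} gives $\sigma^{-2}\qq_N(x_N)\sim(2\pi T)^{-1/2}$. Hence
\[
H(N,x_N)=\log\big(\sigma^{-2}K^\beta_{0,N}(0,x_N)\big)+O(\log T).
\]
As $T=x_N^8/(4N^7)$, this proves the convergence of \eqref{eq:TW}. Finally, if $v\le N^{-\delta}$, take $\eps\le\delta/4$. Then \eqref{eq:rate} follows from the tightness of the first vector in \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:LLN}]
It remains to prove the first claim. Passing to subsequences, we may assume that $T\le v^{-2}$ for all $N$, or that $T>v^{-2}$ for all $N$. The first case is covered by \eqref{eq:TW}. In the second case $N$ may exceed every power of $1/v$, and we use affine terminal data.

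Take $\eps=1/10$, $a=\sigma^2\beta^{1/2}$, $n=\lceil\beta^{1/4}T\rceil$, and $r_1=N-(n+1)m$. Then $a\le1/(4\ell)$ and $\sigma^4(N-r_1)\lesssim n=o(T)$. For $b\in\{0,a,-a\}$ and $r\in\{r_1,N\}$, let
\[
A^b(r):=\log\sum_yK^\beta_{0,r}(0,y)\,e^{B(y-vr)+b(y-vr)} .
\]
Consider the analogous quantity for $Z$. By the shear invariance in (S1), it has the law of $b^2r/2+B(br)$ plus a variable to which (S3) applies. Now $b^2r\le\beta T$ and $B(br)=O_\P(\beta^{1/4}T^{1/2})$. Since $T>v^{-2}$, both $\beta^{1/4}T^{1/2}$ and $T^{1/3}$ are $O(\beta T)$. Theorem \ref{th:comp}, with test functions that vary on the scale $\beta T$, therefore gives
\begin{equation}\label{eq:aff}
A^b(r)=-\frac{\sigma^4r}{24}+O_\P(\beta T).
\end{equation}
In particular, $\log K^\beta_{0,N}(0,x_N)\le A^0(N)=-T/24+o_\P(T)$.

For the lower bound, let $I=\{y:|y-vr_1|\le n\ell/4\}$. The sites outside $I$ contribute at most
\[
e^{-an\ell/4}\big(e^{A^a(r_1)}+e^{A^{-a}(r_1)}\big)
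\]
to $e^{A^0(r_1)}$. We have $an\ell\gtrsim\beta^{3/4+\eps}T\gg\beta T$. So by \eqref{eq:aff}, with probability tending to one, at least half of $e^{A^0(r_1)}$ comes from $I$. Also, $\sup_{|h|\le n\ell/4}B(h)=O_\P(\sqrt n)$. Lemma \ref{le:steer} now gives
\[
\log K^\beta_{0,N}(0,x_N)\ge A^0(r_1)-O_\P(n)-\log\ell=-\frac T{24}-o_\P(T).
\]
Finally, $N\le4T^5$, so $\log\qq_N(x_N)=O(\log N)=o(T)$. Hence $H(N,x_N)=-T/24+o_\P(T)$, as claimed.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, \emph{The Green's function of the parabolic Anderson model and the continuum directed polymer}, arXiv:2208.11255.
\bibitem{BC} G. Barraquand, I. Corwin, \emph{Random-walk in Beta-distributed random environment}, Probab. Theory Related Fields 167 (2017).
\bibitem{BG} L. Bertini, G. Giacomin, \emph{Stochastic Burgers and KPZ equations from particle systems}, Comm. Math. Phys. 183 (1997).
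\bibitem{BCFV} A. Borodin, I. Corwin, P. Ferrari, B. Vet\H{o}, \emph{Height fluctuations for the stationary KPZ equation}, Math. Phys. Anal. Geom. 18 (2015); arXiv:1407.6977.
\bibitem{CP} E. Cator, L. Pimentel, \emph{On the local fluctuations of last-passage percolation models}, Stochastic Process. Appl. 125 (2015).
\bibitem{DDP} S. Das, H. Drillick, S. Parekh, \emph{Multiplicative SHE limit of random walks in space-time random environments}, Probab. Theory Related Fields.
\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, \emph{The directed landscape}, Acta Math. 229 (2022).
\bibitem{DZ} D. Dauvergne, L. Zhang, \emph{Characterization of the directed landscape from the KPZ fixed point}, arXiv:2412.13032.
\bibitem{DPS} H. Drillick, S. Parekh, F. Sau, \emph{The critical KPZ scale for the averaging process}, arXiv:2607.21443.
\bibitem{GRSZ} P. Groisman, A. Ram\'irez, S. Saglietti, S. Zaninovich, \emph{A universality property for large deviations of RWRE close to the axis}, arXiv:2601.19024.
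\bibitem{KQ} A. Krishnan, J. Quastel, \emph{Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder}, Ann. Appl. Probab. 28 (2018); arXiv:1610.06975.
\bibitem{Nak} M. Nakashima, \emph{Free energy of directed polymers in random environment in $1+1$-dimension at high temperature}, Electron. J. Probab. 24 (2019); arXiv:1611.04720.
\bibitem{Par} S. Parekh, \emph{Hierarchy of KPZ limits arising from directed random walk models in random media}, preprint (2024).
\bibitem{QS} M. Quattropani, F. Sau, \emph{Mixing of the averaging process and its discrete dual on finite-dimensional geometries}, Ann. Appl. Probab. 33 (2023).
\bibitem{Ran} J. Ransford, \emph{Universality of directed polymers in the intermediate disorder regime}, arXiv:2304.04871.
\bibitem{Wu} X. Wu, \emph{The KPZ equation and the directed landscape}, arXiv:2301.00547.
\bibitem{YZ} A. Yilmaz, O. Zeitouni, \emph{Differing averaged and quenched large deviations for random walks in random environments in dimensions two and three}, Comm. Math. Phys. 300 (2010); arXiv:0910.1169.
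\end{thebibliography}

\end{document}
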